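\documentclass{amsart}
\usepackage{enumitem}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dist}{dist}

\title{Rapid decay without the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct finitely generated groups with the rapid decay property whose reduced C$^*$-algebras fail Grothendieck's approximation property. The theorem of Haagerup \cite{Haa79} and Jolissaint--Valette \cite{JV91} on the metric approximation property therefore does not extend to all groups with rapid decay, even if no bound is imposed on the approximating maps. For every $p\neq 2$, one of these groups also has a noncommutative $L^p$-space without the approximation property.

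The groups are amalgamated free products of two free groups. It follows that a reduced amalgamated free product of two copies of $C^*_r(\mathbb{F}_2)$ can fail the approximation property as a Banach space.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a finitely generated group with word length $|\cdot|$. Let $\lambda$ be its left regular representation. The group has the rapid decay property, or property RD \cite{Jol90}, if there are constants $C,s$ such that
\[\|\lambda(f)\|\leq Cr^s\|f\|_2\]
for all $r\geq 1$ and all $f\in\mathbb{C}G$ supported in the ball of radius $r$. A Banach space has the approximation property of Grothendieck \cite{Gro55} if its identity is a limit of finite rank operators, uniformly on compact subsets. It has the metric approximation property if these operators can be taken contractive. In this article, the words \emph{approximation property} without further qualification always refer to this Banach space notion.

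Rapid decay first appeared as a tool for proving the metric approximation property. Haagerup \cite{Haa79} established it for the free group $\mathbb{F}_n$ and used it to truncate the positive definite functions $e^{-t|\cdot|}$, which gives finite rank contractions approximating the identity of $C^*_r(\mathbb{F}_n)$. Jolissaint and Valette \cite{JV91} extended the argument to groups which have rapid decay with respect to a conditionally negative definite length function (see also \cite{BN06}). This leaves the question of whether rapid decay alone is enough. Cocompact lattices in $\mathrm{SL}_3$ over a local field have property RD \cite{RRS98,Laf00}, and Lafforgue and de la Salle \cite{LS11} proved that their reduced C$^*$-algebras fail the \emph{operator} approximation property. Their result concerns completely bounded maps and does not decide the Banach space question. We answer that question negatively.

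\begin{theorem*}[Theorem~\ref{main}]
For every integer $d\geq 3$ there is a finitely generated torsion-free group $\Gamma_d$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\Gamma_d$ has property RD.
\item $\Gamma_d$ is an amalgamated free product of two free groups.
\item The reduced C$^*$-algebra, the Fourier algebra and the von Neumann algebra of $\Gamma_d$ fail the approximation property. So does $L^p(L(\Gamma_d))$ whenever $|1/p-1/2|>1/d$.
\end{enumerate}
\end{theorem*}

The first C$^*$-algebra shown to fail the approximation property was $B(\ell^2)$ \cite{Sza81}. The closest earlier result is the recent preprint \cite{Pre26}, which proves that $C^*_r(\mathrm{SL}_3(\mathbb{Z}))$ fails it. The group $\mathrm{SL}_3(\mathbb{Z})$ contains solvable subgroups of exponential growth, so it embeds in no group with property RD \cite{Jol90}. Since it has a fixed point in every tree on which it acts \cite{Ser77}, it embeds in no amalgam of free groups either.

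Point (ii) bears on a second question, that of the permanence of approximation properties under reduced amalgamated free products. Dykema \cite{Dyk04} showed that exactness is always preserved. For the completely contractive approximation property there are positive results for amalgams of amenable groups over a finite subgroup \cite{BP93} and for free products of groups \cite{RX06}. Free group C$^*$-algebras have this property \cite{DH85}. We show that their amalgamated free products need not even have the approximation property: there is a group $\mathbb{F}_2\star_H\mathbb{F}_2$ for which it fails in the reduced C$^*$-algebra and in all the $L^p$-spaces with $p\neq2$ (see Corollary \ref{amalgam}).

The construction starts from a graph whose vertices are arranged in finite layers $V_1,V_2,\ldots$, each vertex being joined to all the vertices of the neighbouring layers. We attach a group element $s_e$ to each edge $e$, and ask that the elements around each vertex form a geometric progression $h,th,t^2h,\ldots$ in a prescribed order. We call this a progression system (see Definition \ref{progression}). The proof has four steps.
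\begin{itemize}
\item Order the edges around each vertex so that those coming from the previous layer form a pseudorandom subset of the progression.
\item Average the diagonal coefficients of an operator $T$ over the elements $s_e$ of one layer. Fourier analysis on the cyclic groups $\langle t\rangle$ shows that these averages converge. Their limit separates the identity from the compact operators.
\item Realize a progression system in a group acting on a CAT(0) square complex with trivial or infinite cyclic vertex stabilizers.
\item When the layers grow polynomially, show that these stabilizers are at most polynomially distorted, in a uniform way. Then use medians in the complex to prove rapid decay.
\end{itemize}
The second step follows the method of telescoping traces of Enflo \cite{Enf73}, and the use of random trigonometric polynomials in that method is due to Davie \cite{Dav73}. A Cauchy sequence of averages escaping to infinity in a group is also the obstruction in \cite{LS11}. The last step adapts the argument of Chatterji and Ruane for cube complexes \cite{CR05}, in the form of Sapir's centroids \cite{Sap15}, to an action which is neither proper nor cocompact.

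Section \ref{section2} introduces progression systems and proves that they obstruct the approximation property. In section \ref{section3} we build the square complex, and we check that the resulting group is a finitely generated amalgam of free groups containing a progression system. Section \ref{section4} contains the proof of rapid decay and the applications.

\section{Progression systems and the approximation property}\label{section2}

\subsection{Balanced labellings}

We call a sequence of integers $(k_n)_{n\geq1}$ admissible if
\[2\leq k_1\leq k_2\leq\cdots,\qquad k_n\rightarrow\infty,\qquad \sup_n k_{n+1}/k_n<\infty.\]
We fix such a sequence. Let $(V_n)_{n\geq1}$ be disjoint sets with $|V_n|=k_n$. Let $\mathcal{G}$ be the graph with vertex set $V=\biguplus_nV_n$ and edge set $E=\biguplus_nE_n$, where
\[E_n=\{\{c,c'\}\mid c\in V_n,\ c'\in V_{n+1}\}.\]
It is connected and bipartite, and has no multiple edges. For $c\in V$ we write $E(c)$ for the set of edges containing $c$. If $c\in V_n$, then $E(c)$ has cardinality $N_n=k_{n-1}+k_{n+1}$, with the convention $k_0=0$.

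A labelling of $\mathcal{G}$ is a family of bijections $j_c:E(c)\rightarrow\{0,\ldots,N_n-1\}$, for $n\geq1$ and $c\in V_n$. The labels given to an edge by its two endpoints are unrelated. For $n\geq2$ and $c\in V_n$, consider the polynomial
\[K_c(z)=\frac{1}{k_{n-1}}\sum_{e\in E(c)\cap E_{n-1}}z^{j_c(e)}-\frac{1}{k_{n+1}}\sum_{e\in E(c)\cap E_n}z^{j_c(e)}.\]
Norms of polynomials are taken on the unit circle, with its Haar probability measure.

\begin{definition}
A labelling is balanced if the following two conditions hold.
\begin{enumerate}[label=\textbf{(Bal\arabic*)}]
\item For all $n\geq2$ and $c\in V_n$, the edges $j_c^{-1}(0)$ and $j_c^{-1}(1)$ belong to $E_{n-1}$.
\item There is a constant $C$ such that $\|K_c\|_\infty\leq C\sqrt{(\log N_n)/N_n}$ for all $n\geq2$ and $c\in V_n$.
\end{enumerate}
\end{definition}

The first condition will only serve to make our groups finitely generated. The second one comes from a classical estimate of Salem and Zygmund \cite{SZ54}. We include a proof of the form that we need.

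\begin{lemma}\label{random}
Let $2\leq P<N$ be integers. There is a subset $D\subset\{0,\ldots,N-1\}$ of cardinality $P$, containing $0$ and $1$, such that the polynomial
\[Q_D(z)=\sum_{j=0}^{N-1}\Big(\mathbf{1}_D(j)-\frac{P}{N}\Big)z^j\]
satisfies $\|Q_D\|_\infty\leq10\sqrt{N\log N}$.
\end{lemma}
\begin{proof}
Let $D_0$ be a random subset containing each $j$ independently with probability $P/N$. Put $u=\sqrt{2N\log N}$. For a fixed $z$ of modulus $1$, the real and imaginary parts of $Q_{D_0}(z)$ are sums of $N$ independent centered variables, each with values in an interval of length at most $1$. Hoeffding's inequality \cite{Hoe63} gives
\[\mathbb{P}(|Q_{D_0}(z)|>2u)\leq4e^{-2u^2/N}=4N^{-4}.\]
As $N\geq3$, we can thus choose $D_0$ so that $|Q_{D_0}|\leq2u$ at all the $N^2$-th roots of unity. The derivative of $Q_{D_0}$ is bounded by $N^2/2$ on the circle, hence $\|Q_{D_0}\|_\infty\leq2u+2$. Evaluating at $1$, we also get $\big||D_0|-P\big|\leq2u$. Add $0$ and $1$ to $D_0$, then add or remove at most $2u+2$ other elements to obtain a set $D$ of cardinality $P$. We have $\|Q_D\|_\infty\leq4u+6\leq10\sqrt{N\log N}$.
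\end{proof}

\begin{proposition}\label{balanced}
The graph $\mathcal{G}$ admits a balanced labelling.
\end{proposition}
\begin{proof}
For $c\in V_1$ choose $j_c$ arbitrarily. For $n\geq2$, let $D$ be given by Lemma \ref{random} with $P=k_{n-1}$ and $N=N_n$. For $c\in V_n$, choose $j_c$ so that $j_c(E(c)\cap E_{n-1})=D$. Then (Bal1) holds, and
\[K_c=\frac{N_n}{k_{n-1}k_{n+1}}\,Q_D.\]
By admissibility the ratios $N_n/k_{n-1}$ and $N_n/k_{n+1}$ are bounded, which gives (Bal2).
\end{proof}

We fix a balanced labelling for the rest of the article.

\begin{definition}\label{progression}
A progression system in a group $G$ is a family $(s_e)_{e\in E}$ of elements of $G$ with the following property: for every $c\in V$ there are $t_c,h_c\in G$, with $t_c$ of infinite order, such that
\begin{equation}\label{geometric}
s_e=t_c^{\,j_c(e)}h_c\qquad\text{for all }e\in E(c).
\end{equation}
\end{definition}

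\subsection{A trace obstruction}

Let $G$ be a discrete group. Let $\tau$ be the canonical trace on its von Neumann algebra $L(G)$. For $1\leq p<\infty$, let $\mathcal{E}_p(G)=L^p(L(G))$ be the completion of $\lambda(\mathbb{C}G)$ for the norm $\|x\|_p=\tau(|x|^p)^{1/p}$. We set $\mathcal{E}_\infty(G)=C^*_r(G)$. The space $\mathcal{E}_1(G)$ is the predual of $L(G)$, and is isometric to the Fourier algebra $A(G)$. If $p'$ is the conjugate exponent of $p$, H\"older's inequality reads $|\tau(xy^*)|\leq\|x\|_p\|y\|_{p'}$.

For a bounded operator $T$ on $\mathcal{E}_p(G)$, we define its diagonal by
\[\widehat{T}(g)=\tau\big(T(\lambda(g))\lambda(g)^*\big),\qquad g\in G.\]
Assume that $G$ contains a progression system $(s_e)_{e\in E}$. For all $n\geq1$ define
\[\beta_n(T)=\frac{1}{k_nk_{n+1}}\sum_{e\in E_n}\widehat{T}(s_e).\]
In particular $\beta_n(\mathrm{id})=1$.

\begin{lemma}\label{compact}
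If $T$ is compact then $\beta_n(T)\rightarrow0$.
\end{lemma}
\begin{proof}
The map $x\mapsto(\tau(x\lambda(g)^*))_{g\in G}$ is a contraction from $\mathcal{E}_p(G)$ to $c_0(G)$. The set $\{T(\lambda(g))\mid g\in G\}$ is relatively compact, so the elements of its image vanish at infinity uniformly. Hence $\widehat{T}\in c_0(G)$.

As $t_c$ has infinite order, the map $e\mapsto s_e$ is injective on each $E(c)$. A given $g\in G$ is therefore equal to $s_e$ for at most $k_n$ edges $e\in E_n$. For every finite subset $F\subset G$ we get
\[|\beta_n(T)|\leq\frac{|F|}{k_{n+1}}\|T\|+\sup_{g\notin F}|\widehat{T}(g)|,\]
and the result follows since $k_n\rightarrow\infty$.
\end{proof}

The next lemma compares two consecutive layers. We write $\alpha=|1/p-1/2|$.

\begin{lemma}\label{increment}
There is a constant $C$ with the following property. For every $n\geq2$ there are finitely many $x_i\in\mathcal{E}_p(G)$ and $\phi_i\in\mathcal{E}_p(G)^*$ such that
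\[\beta_{n-1}(T)-\beta_n(T)=\sum_i\phi_i(Tx_i)\]
for all bounded operators $T$ on $\mathcal{E}_p(G)$, and
\[\sum_i\|\phi_i\|\|x_i\|_p\leq Ck_n^{-\alpha}(\log k_n)^{3/2}.\]
\end{lemma}
\begin{proof}
Put $N=N_n$. For $c\in V_n$, write $K_c(z)=\sum_{j=0}^{N-1}\kappa_c(j)z^j$. Every edge of $E_{n-1}\cup E_n$ has exactly one endpoint in $V_n$, so \eqref{geometric} gives
\begin{equation}\label{difference}
\beta_{n-1}(T)-\beta_n(T)=\frac{1}{k_n}\sum_{c\in V_n}\sum_{j=0}^{N-1}\kappa_c(j)\,\widehat{T}(t_c^jh_c).
\end{equation}
Let $\Delta(z)=1+z+\cdots+z^{N-1}$. For $c\in V_n$ and an $N$-th root of unity $\zeta$, define
\[a_{c,\zeta}=K_c(\zeta\lambda(t_c))\lambda(h_c),\qquad b_{c,\zeta}=\Delta(\zeta\lambda(t_c))\lambda(h_c).\]
For $0\leq j,l<N$, the average of $\zeta^{j-l}$ is $1$ if $j=l$ and $0$ otherwise. As the coefficients $\kappa_c(j)$ are real, we obtain
\begin{equation}\label{average}
\sum_{j=0}^{N-1}\kappa_c(j)\,\widehat{T}(t_c^jh_c)=\frac1N\sum_{\zeta}\tau\big(T(a_{c,\zeta})b_{c,\zeta}^*\big)=\frac1N\sum_{\zeta}\tau\big(T(b_{c,\zeta})a_{c,\zeta}^*\big).
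\end{equation}

Since $t_c$ has infinite order, the spectral distribution of $\zeta\lambda(t_c)$ with respect to $\tau$ is the Haar measure. For all $1\leq q\leq\infty$ we thus have $\|a_{c,\zeta}\|_q\leq\|K_c\|_\infty$ and $\|b_{c,\zeta}\|_q=\|\Delta\|_q$. The bound $|\Delta(e^{i\theta})|\leq\min(N,\pi/|\theta|)$ for $|\theta|\leq\pi$ gives $\|\Delta\|_1\leq1+\log N$. Take $q=\min(p,p')$, so that $1-1/q=1/2-\alpha$. Then
\[\|\Delta\|_q\leq\|\Delta\|_1^{1/q}\|\Delta\|_\infty^{1-1/q}\leq(1+\log N)N^{1/2-\alpha}.\]
Insert in \eqref{difference} the first expression of \eqref{average} if $p\geq2$, and the second one if $p<2$. In both cases we obtain an average of terms $\tau(T(x)y^*)$ with
\[\|x\|_p\|y\|_{p'}\leq\|K_c\|_\infty\|\Delta\|_q\leq C'N^{-\alpha}(\log N)^{3/2},\]
where the constant $C'$ comes from (Bal2). We conclude by H\"older's inequality, as $N_n/k_n$ is bounded above and below.
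\end{proof}

\begin{theorem}\label{obstruction}
Let $G$ be a discrete group containing a progression system. Let $1\leq p\leq\infty$. Assume that
\begin{equation}\label{summable}
\sum_{n\geq1}k_n^{-|1/p-1/2|}(\log k_n)^{3/2}<\infty.
\end{equation}
Then there is a compact subset of $\mathcal{E}_p(G)$ on which the identity is not a uniform limit of compact operators. In particular, $\mathcal{E}_p(G)$ fails the approximation property.
\end{theorem}
\begin{proof}
The functional $\beta_1$ is a finite sum of terms $T\mapsto\phi(Tx)$. By Lemma \ref{increment} and \eqref{summable}, the limit $\beta(T)=\lim_n\beta_n(T)$ exists for every bounded operator $T$, and has the form
\[\beta(T)=\sum_{i\geq1}\phi_i(Tx_i),\qquad\sum_{i\geq1}\|\phi_i\|\|x_i\|_p<\infty.\]
After rescaling each pair $(\phi_i,x_i)$, we may assume that $x_i\rightarrow0$ and $\sum_i\|\phi_i\|\leq1$. The set $\{x_i\mid i\geq1\}\cup\{0\}$ is then compact. If $T$ is a compact operator, Lemma \ref{compact} gives
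\[1=\beta(\mathrm{id}-T)\leq\sup_{i}\|x_i-Tx_i\|_p.\qedhere\]
\end{proof}

\begin{example}\label{sequences}
For an integer $d\geq1$, the sequence $k_n=(n+1)^d$ is admissible. It satisfies \eqref{summable} when $|1/p-1/2|>1/d$. This includes $p=1$ and $p=\infty$ as soon as $d\geq3$. The sequence $k_n=2^n$ is also admissible, and satisfies \eqref{summable} for all $p\neq2$.
\end{example}

\section{An action on a square complex}\label{section3}

\subsection{A complex of infinite cyclic groups}

The relations \eqref{geometric} define a group by a presentation, but one has to check that they do not force the $t_c$ to have finite order. We use nonpositive curvature for this. Our reference for complexes of groups is \cite[Chapter III.$\mathcal{C}$]{BH99}. We need the following special case of the developability theorem.

\begin{theorem}[{\cite[III.$\mathcal{C}$.4.17, 4.18]{BH99}}]\label{developable}
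Consider a complex of groups over a connected complex $Y$ made of Euclidean unit squares. Assume that the link of each vertex in its local development has no cycle of fewer than four edges. Then the complex of groups comes from an action without inversions of its fundamental group on a CAT(0) square complex $X$, with quotient $Y$.
\end{theorem}

In this situation the stabilizer of a cell of $X$ is isomorphic to the local group of its image. The link of a vertex of $X$, with the action of its stabilizer and its projection to $Y$, is the link in the corresponding local development.

Let $Y$ be the following square complex. Its vertices are the elements of $V$ together with two further vertices $v_+$ and $v_-$. It has two edges $[v_+,c]$ and $[v_-,c]$ for each $c\in V$. For each $e=\{c,c'\}\in E$, it has one square $Y_e$ with consecutive vertices $v_+,c,v_-,c'$. Topologically, $Y$ is the suspension of $\mathcal{G}$.

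We define a complex of groups over $Y$ by putting the group $\mathbb{Z}$ at each vertex $c\in V$ and the trivial group on all the other cells. The twisting element attached to the flag $Y_e\supset[v_-,c]\ni c$ is $-j_c(e)$, and all the other twisting elements are trivial. There is no cocycle condition to check in dimension two.

The link of $v_+$ and of $v_-$ in the local development is $\mathcal{G}$. The link of $c\in V$ is the graph $L_c$ with vertex set $\mathbb{Z}\times\{+,-\}$ and edge set $\mathbb{Z}\times E(c)$, in which
\[(k,e)\text{ joins }(k,+)\text{ to }(k+j_c(e),-).\]
The group $\mathbb{Z}$ acts on $L_c$ by translations. The vertex $(k,\pm)$ lies over $[v_\pm,c]$ and the edge $(k,e)$ lies over $Y_e$. The graph $L_c$ is bipartite, and it has no multiple edges because $j_c$ is injective. Hence Theorem \ref{developable} applies.

\begin{definition}
We denote by $\Gamma$ the fundamental group of this complex of groups and by $X$ the associated CAT(0) square complex. A vertex of $X$ lying over $v_+$ or $v_-$ is called a pole. A vertex lying over an element of $V_n$ is called a cone vertex of level $n$. An edge of $X$ lying over $[v_\pm,c]$ with $c\in V_n$ has level $n$ and colour $\pm(-1)^n$.
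\end{definition}

The action of $\Gamma$ preserves levels and colours. It is free on poles and on edges, while the stabilizer of a cone vertex is infinite cyclic. In a square, adjacent edges have different colours. Opposite edges have the same colour, and their levels differ by exactly one. Thus each hyperplane of $X$ has a colour, that of its dual edges, and two hyperplanes of the same colour do not cross.

We write $\dist$ for the edge path metric on the vertices of $X$, and
\[I(x,y)=\{m\mid\dist(x,m)+\dist(m,y)=\dist(x,y)\}\]
for the interval between two vertices. We will use the following standard properties of CAT(0) square complexes \cite{Sag95,Che00}.
\begin{enumerate}[label=\textbf{(H\arabic*)}]
\item A hyperplane is a tree and cuts $X$ into two components. It has at most one dual edge at each vertex. Two distinct hyperplanes cross in at most one square.
\item An edge path is geodesic if and only if it crosses no hyperplane twice. Thus $\dist(x,y)$ is the number of hyperplanes separating $x$ from $y$.
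\item For any three vertices $x,y,z$, the intersection $I(x,y)\cap I(y,z)\cap I(z,x)$ consists of one vertex, called their median.
\item Two distinct edges at a vertex $m$ whose hyperplanes both separate $m$ from a vertex $w$ are adjacent sides of a square.
\end{enumerate}

\subsection{The structure of the group}

We fix a pole $o$ over $v_+$ and a pole $o_-$ over $v_-$. The stabilizer of $o$ is trivial. Hence for each $c\in V$ there is a unique neighbour $\tilde c$ of $o$ over $c$, and for each $e\in E$ there is a unique square $X_e$ over $Y_e$ containing $o$. The vertex of $X_e$ opposite to $o$ lies over $v_-$. It is therefore equal to $s_eo_-$ for a unique $s_e\in\Gamma$.

For each $c\in V$ we identify the link of $\tilde c$ with $L_c$. Composing with a translation, we may assume that the edge $[\tilde c,o]$ corresponds to $(0,+)$. We let $t_c\in\Gamma$ be the generator of the stabilizer of $\tilde c$ which acts on $L_c$ as the translation by $1$.

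\begin{proposition}\label{system}
The family $(s_e)_{e\in E}$ is a progression system in $\Gamma$. Moreover $\Gamma$ is generated by the finite set $\{s_e\mid e\in E_1\}$.
\end{proposition}
\begin{proof}
Let $c\in V$. Let $h_co_-$ be the other endpoint of the edge at $\tilde c$ corresponding to $(0,-)$. The edge corresponding to $(k,-)$ then ends at $t_c^kh_co_-$. For $e\in E(c)$, the square $X_e$ contains $[\tilde c,o]$ and lies over $Y_e$, so its corner at $\tilde c$ is the edge $(0,e)$ of $L_c$. Its other side at $\tilde c$ thus corresponds to $(j_c(e),-)$. This gives $s_eo_-=t_c^{\,j_c(e)}h_co_-$, and \eqref{geometric} follows. The element $t_c$ has infinite order by construction.

Let $\Gamma'$ be the subgroup generated by all the $s_e$. Put $e_0=j_c^{-1}(0)$ and $e_1=j_c^{-1}(1)$. We have
\begin{equation}\label{recover}
h_c=s_{e_0},\qquad t_c=s_{e_1}s_{e_0}^{-1},
\end{equation}
so $\Gamma'$ contains every $t_c$. Consider the subcomplex $Z=\bigcup_{e\in E}X_e$. Its vertices are $o$, the $\tilde c$ and the $s_eo_-$. If $gZ$ and $Z$ share a vertex, then $g$ is trivial, or a power of some $t_c$, or of the form $s_es_{e'}^{-1}$. In all cases $g\in\Gamma'$. The translates of $Z$ cover $X$, which is connected. Hence any $gZ$ is joined to $Z$ by a finite chain of translates in which consecutive terms share a vertex, and $\Gamma'=\Gamma$.

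Finally let $n\geq2$ and $c\in V_n$. By (Bal1), the edges $e_0$ and $e_1$ belong to $E_{n-1}$. By \eqref{geometric} and \eqref{recover}, the $s_e$ with $e\in E_n$ thus lie in the subgroup generated by the $s_e$ with $e\in E_{n-1}$. The second assertion follows by induction.
\end{proof}

\begin{proposition}\label{splitting}
The group $\Gamma$ is an amalgamated free product $\Gamma_+\star_H\Gamma_-$ of two free groups of countable rank. In particular it is torsion-free.
\end{proposition}
\begin{proof}
Let $X^-$ be the graph made of all the vertices of $X$ and of the edges of colour $-1$. The hyperplanes of colour $+1$ are pairwise disjoint, and their complement deformation retracts onto $X^-$. Let $\mathcal{T}$ be the graph with one vertex for each component of $X^-$ and one edge for each hyperplane of colour $+1$, joining the two adjacent components. It is connected, and every edge disconnects it by (H1). So $\mathcal{T}$ is a tree, on which $\Gamma$ acts.

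The image of $X^-$ in $Y$ is the disjoint union of two stars. One joins $v_+$ to the vertices of odd level, and the other joins $v_-$ to the vertices of even level. Edge paths in $Y$ lift to $X$, so $\Gamma$ has two orbits of vertices in $\mathcal{T}$. The midcubes of colour $+1$ in $Y$ form a copy of $\mathcal{G}$, which is connected. Paths in this copy lift to hyperplanes, so $\Gamma$ has one orbit of edges in $\mathcal{T}$. Every edge of colour $+1$ joins the two stars, hence $\Gamma\backslash\mathcal{T}$ is a segment. By Bass--Serre theory \cite{Ser77}, $\Gamma$ is the amalgam of the stabilizers $\Gamma_+$ and $\Gamma_-$ of two components of $X^-$.

Two distinct edges of the same colour at a vertex are not adjacent in the link, so they meet at an angle of at least $\pi$. A path without backtracking in $X^-$ is therefore a local geodesic for the CAT(0) metric, and cannot be closed. Thus the components of $X^-$ are trees. Each group $\Gamma_\pm$ acts on such a tree with trivial edge stabilizers. The quotient is a countable star, with the trivial group at the centre and $\mathbb{Z}$ at the leaves. Hence $\Gamma_\pm$ is a free product of countably many copies of $\mathbb{Z}$. A finite subgroup of $\Gamma$ fixes a vertex of $\mathcal{T}$, so it is trivial.
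\end{proof}

\section{Estimating convolution norms}\label{section4}

\subsection{Rapid decay}

In this subsection we fix an integer $d\geq1$ and take $k_n=(n+1)^d$. Thus $N_n\leq2(n+2)^d$. By Proposition \ref{system} we can fix a finite symmetric generating set $\Sigma$ of $\Gamma$, with word length $|\cdot|$.

The median of three points of the orbit $\Gamma o$ can be a cone vertex, with infinite stabilizer. In that case we will replace it by one of the edges containing it. To count the possible choices, we need a notion of angle.

\begin{definition}
Let $\epsilon,\epsilon'$ be two edges at $\tilde c$, corresponding to vertices $(k,\pm)$ and $(k',\pm)$ of $L_c$, the two signs being arbitrary. Their winding angle is $\angle(\epsilon,\epsilon')=|k-k'|$. It is invariant under the stabilizer of $\tilde c$. We extend it by $\Gamma$-invariance to all pairs of edges having a common cone vertex.
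\end{definition}

The winding angle is a pseudometric on the set of edges at a cone vertex $m$. Its balls of radius $B$ have at most $2(2B+1)$ elements. If $m$ has level $n$, then two sides of a square meeting at $m$ have winding angle at most $N_n$.

For a vertex $w\neq m$, let $\Lambda_m(w)$ be the set of edges at $m$ whose hyperplane separates $m$ from $w$. These are the first edges of the geodesics from $m$ to $w$.

\begin{lemma}\label{directions}
Let $m$ be a cone vertex of level $n$. For every vertex $w\neq m$, the set $\Lambda_m(w)$ is nonempty and has diameter at most $N_n$. If $w$ and $w'$ are adjacent vertices, both different from $m$, then $\Lambda_m(w)\cup\Lambda_m(w')$ has diameter at most $N_n$.
\end{lemma}
\begin{proof}
The first assertion follows from (H2) and (H4). For the second one, the sets of hyperplanes separating $m$ from $w$ and from $w'$ differ by a single element. So one of the sets $\Lambda_m(w)$, $\Lambda_m(w')$ contains the other.
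\end{proof}

The next lemma is the only place where the polynomial growth of the layers is used.

\begin{lemma}\label{angle}
There are constants $C_0,C_1\geq1$ with the following property. Let $r\geq1$ and let $x,y\in\Gamma$ satisfy $|x^{-1}y|\leq r$. Then $\dist(xo,yo)\leq C_0r$, and for every cone vertex $m\in I(xo,yo)$ the set $\Lambda_m(xo)\cup\Lambda_m(yo)$ has diameter at most $C_1r^{d+1}$.
\end{lemma}
\begin{proof}
For each $\sigma\in\Sigma$ choose an edge path from $o$ to $\sigma o$. Let $C_0\geq1$ be an upper bound for the lengths of these finitely many paths, for the levels of their edges, and for the winding angles between consecutive edges at their cone vertices. Concatenating translates of these paths, we get an edge path
\[\gamma=(w_0,\ldots,w_k),\qquad w_0=xo,\quad w_k=yo,\quad k\leq C_0r.\]
This proves the first assertion. The concatenations take place at poles, so the bounds on levels and on winding angles also hold along $\gamma$.

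Let $m\in I(xo,yo)$ be a cone vertex of level $n$. We first bound $n$. Take $\epsilon\in\Lambda_m(yo)$. It lies on a geodesic from $xo$ to $yo$, so its hyperplane $\mathfrak{h}$ separates $xo$ from $yo$. Hence $\mathfrak{h}$ is dual to an edge $\epsilon'$ of $\gamma$. The geodesic of the tree $\mathfrak{h}$ from the midpoint of $\epsilon'$ to that of $\epsilon$ goes through some number $l\geq0$ of distinct squares. On a given side of $\mathfrak{h}$, the edges of these squares parallel to $\mathfrak{h}$ form a path of length $l$ from an endpoint of $\epsilon'$ to an endpoint of $\epsilon$. Its hyperplanes cross $\mathfrak{h}$ in distinct squares, so this path is geodesic by (H1) and (H2). Both of its endpoints are at distance at most $C_0r$ from $xo$, whence $l\leq2C_0r$. The level of the edges dual to $\mathfrak{h}$ changes by one across each square. Therefore
\[n\leq C_0+l\leq3C_0r.\]

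We now follow $\gamma$ as seen from $m$. For each $i$ such that $w_i\neq m$, choose any $\epsilon_i\in\Lambda_m(w_i)$. This includes $i=0$ and $i=k$, since $w_0$ and $w_k$ are poles. If $w_i$ and $w_{i+1}$ are both different from $m$, then $\angle(\epsilon_i,\epsilon_{i+1})\leq N_n$ by Lemma \ref{directions}. If $w_i=m$, then $\epsilon_{i-1}$ and $\epsilon_{i+1}$ are the edges $[w_{i-1},m]$ and $[m,w_{i+1}]$ of $\gamma$, so $\angle(\epsilon_{i-1},\epsilon_{i+1})\leq C_0$. The triangle inequality gives
\[\angle(\epsilon_0,\epsilon_k)\leq C_0r(N_n+C_0)\leq C_0r\big(2(3C_0r+2)^d+C_0\big).\]
The right hand side is at most $C_1r^{d+1}$ for a suitable $C_1$. It also bounds the diameters of $\Lambda_m(xo)$ and of $\Lambda_m(yo)$, by Lemma \ref{directions}.
\end{proof}

Let $\Omega$ be the disjoint union of the set of poles and of the set of edges of $X$. Recall that $\Gamma$ acts freely on $\Omega$. The following proposition is a form of the centroid property of \cite{Sap15}.

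\begin{proposition}\label{centroid}
There is a constant $C_2$ such that for every $r\geq1$ there are subsets $M(x,y)\subset\Omega$, indexed by $x,y\in\Gamma$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $M(gx,gy)=gM(x,y)$ for all $g,x,y\in\Gamma$.
\item $|M(x,y)|\leq C_2r^{d+3}$ for all $x,y\in\Gamma$.
\item If $|x^{-1}y|\leq r$, then $M(1,x)\cap M(1,y)\cap M(x,y)\neq\emptyset$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $R=C_0r$ and $B=C_1r^{d+1}$. Define
\[J(x,y)=\{m\in I(xo,yo)\mid\dist(m,yo)\leq R\}.\]
Let $M(x,y)$ consist of the poles in $J(x,y)$ and, for each cone vertex $m\in J(x,y)$, of the edges at $m$ whose winding angle with every element of $\Lambda_m(yo)$ is at most $B$. Property (i) is clear.

Consider the hyperplanes of a given colour which separate $xo$ from $yo$. They do not cross, so their halfspaces containing $yo$ are totally ordered by inclusion. For $m\in I(xo,yo)$, those halfspaces which do not contain $m$ form an initial segment of this chain. By (H2), $m$ is determined by the lengths of these two segments, one for each colour, and their sum is $\dist(m,yo)$. Hence $|J(x,y)|\leq(R+1)^2$ and
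\[|M(x,y)|\leq2(2B+1)(R+1)^2.\]
This gives (ii).

Assume that $|x^{-1}y|\leq r$, and let $m$ be the median of $o$, $xo$ and $yo$. As $m\in I(xo,yo)$, Lemma \ref{angle} shows that it is at distance at most $R$ from both $xo$ and $yo$. So $m\in J(1,x)\cap J(1,y)\cap J(x,y)$. If $m$ is a pole, it belongs to the intersection in (iii). If $m$ is a cone vertex, then by Lemma \ref{angle} every edge of $\Lambda_m(yo)$ belongs to that intersection.
\end{proof}

\begin{theorem}\label{RD}
Assume that $k_n=(n+1)^d$. There is a constant $C$ such that
\[\|\lambda(f)\|\leq Cr^{3(d+3)/2}\|f\|_2\]
for all $r\geq1$ and all $f\in\mathbb{C}\Gamma$ supported in the ball of radius $r$. In particular, $\Gamma$ has property RD.
\end{theorem}
\begin{proof}
The left and right regular representations are unitarily equivalent. It thus suffices to bound
\[S=\sum_{x,y\in\Gamma}|f(x^{-1}y)|\,\xi(x)\eta(y)\]
for nonnegative $\xi,\eta\in\ell^2\Gamma$. Let $M(x,y)$ be given by Proposition \ref{centroid} and put $K=C_2r^{d+3}$. For $\omega\in\Omega$ define
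\[\xi_\omega(x)=\xi(x)\mathbf{1}_{M(1,x)}(\omega),\qquad\eta_\omega(y)=\eta(y)\mathbf{1}_{M(1,y)}(\omega),\qquad f_\omega(x,y)=|f(x^{-1}y)|\,\mathbf{1}_{M(x,y)}(\omega).\]
By property (iii) and the Cauchy--Schwarz inequality,
\[S\leq\sum_{\omega\in\Omega}\sum_{x,y\in\Gamma}f_\omega(x,y)\xi_\omega(x)\eta_\omega(y)\leq\sum_{\omega\in\Omega}\|f_\omega\|_{\ell^2(\Gamma\times\Gamma)}\|\xi_\omega\|_2\|\eta_\omega\|_2.\]
The map $x\mapsto x^{-1}\omega$ is injective because the action on $\Omega$ is free. Properties (i) and (ii) then give
\[\|f_\omega\|_{\ell^2(\Gamma\times\Gamma)}^2=\sum_{g\in\Gamma}|f(g)|^2\,\big|\{x\in\Gamma\mid x^{-1}\omega\in M(1,g)\}\big|\leq K\|f\|_2^2.\]
Property (ii) also gives $\sum_\omega\|\xi_\omega\|_2^2\leq K\|\xi\|_2^2$ and $\sum_\omega\|\eta_\omega\|_2^2\leq K\|\eta\|_2^2$. A second application of the Cauchy--Schwarz inequality yields $S\leq K^{3/2}\|f\|_2\|\xi\|_2\|\eta\|_2$.
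\end{proof}

\subsection{Applications}

We can now prove the result stated in the introduction.

\begin{theorem}\label{main}
For every integer $d\geq3$ there is a finitely generated torsion-free group $\Gamma_d$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\Gamma_d$ has property RD.
\item $\Gamma_d$ is an amalgamated free product of two free groups.
\item The Banach spaces $C^*_r(\Gamma_d)$, $A(\Gamma_d)$ and $L(\Gamma_d)$ fail the approximation property. So does $L^p(L(\Gamma_d))$ whenever $|1/p-1/2|>1/d$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\Gamma_d$ be the group of section \ref{section3} for $k_n=(n+1)^d$ and a balanced labelling, which exists by Proposition \ref{balanced}. It is finitely generated and contains a progression system by Proposition \ref{system}. Theorem \ref{RD} gives (i). Proposition \ref{splitting} gives (ii) and torsion-freeness. Theorem \ref{obstruction} and Example \ref{sequences} give (iii), except for $L(\Gamma_d)$. This last space is the dual of $A(\Gamma_d)$, and a Banach space has the approximation property whenever its dual does \cite{Gro55}.
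\end{proof}

In particular $C^*_r(\Gamma_d)$ has no Schauder basis, and no net of finitely supported Fourier multipliers converging pointwise to $1$ is uniformly bounded on it. The C$^*$-algebra can also be taken simple.

\begin{corollary}
There is a finitely generated group $G$ with property RD such that $C^*_r(G)$ is simple and exact, has a unique tracial state, and fails the approximation property.
\end{corollary}
\begin{proof}
Take $G=\Gamma_3\star\mathbb{Z}$. Property RD is stable under free products \cite{Jol90}. The reduced C$^*$-algebra of a free product of two infinite groups is simple with a unique tracial state \cite{PS79}. Free groups are exact, and exactness is stable under amalgamated free products \cite{Dyk04}. Finally, $G$ contains the progression system of $\Gamma_3$, so Theorem \ref{obstruction} applies.
\end{proof}

If we do not ask for rapid decay, a single amalgam works for all exponents.

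\begin{corollary}\label{amalgam}
There are two embeddings of a free group $H$ into $\mathbb{F}_2$ such that, for $G=\mathbb{F}_2\star_H\mathbb{F}_2$, the reduced amalgamated free product
\[C^*_r(G)\cong C^*_r(\mathbb{F}_2)\star_{C^*_r(H)}C^*_r(\mathbb{F}_2)\]
and the spaces $L^p(L(G))$, for all $1\leq p<\infty$ with $p\neq2$, fail the approximation property.
\end{corollary}
\begin{proof}
Let $\Gamma=\Gamma_+\star_H\Gamma_-$ be the group of section \ref{section3} for $k_n=2^n$. Embed each of the countable free groups $\Gamma_\pm$ into $\mathbb{F}_2$. By the normal form theorem for amalgams \cite{Ser77}, $\Gamma$ embeds into $G=\mathbb{F}_2\star_H\mathbb{F}_2$. Hence $G$ contains a progression system, and the result follows from Theorem \ref{obstruction} and Example \ref{sequences}.
\end{proof}

\begin{remark}
The operator approximation property implies the approximation property, as one sees by placing a null sequence on the diagonal of an infinite matrix. So the C$^*$-algebras above fail the operator approximation property, and by \cite{HK94} the groups fail property AP of Haagerup and Kraus.
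\end{remark}

\begin{remark}
The function $g\mapsto\dist(o,go)$ on $\Gamma_d$ counts separating hyperplanes, so it is a conditionally negative definite length function. It vanishes only at the identity. However it is bounded on each subgroup $\langle t_c\rangle$, so $\Gamma_d$ does not have rapid decay with respect to it. This is why the theorem of \cite{JV91} does not apply.
\end{remark}

Our construction uses infinitely many relations. It does not tell whether a finitely presented group with property RD, for instance a cocompact lattice in $\mathrm{SL}_3(\mathbb{Q}_p)$, can have a reduced C$^*$-algebra without the approximation property.

\end{document}
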